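\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\Lie}{\mathcal L}
\newcommand{\hn}{\hat\nabla}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title{Stable trapping and the failure of asymptotic stability\\ for vacuum black strings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that no subextremal Kerr black string, the product of a Kerr or Schwarzschild black hole with a circle, is asymptotically stable as a solution of the five-dimensional vacuum Einstein equations. There is no restriction on the length of the circle, so the result includes Schwarzschild strings below the Gregory--Laflamme threshold. Each of these spacetimes is a limit of smooth, exactly time-periodic vacuum black holes with a regular horizon and only two Killing fields. The new solutions carry a high frequency gravitational wave concentrated on a stably trapped null geodesic. For linear waves, stable trapping slows decay to the logarithmic rate of Burq and Moschidis. For the Einstein equations, it can remove decay altogether. The proof rests on an identity for stable circular orbits in vacuum, by which the spin of a gravitational wave lowers its frequency more than confinement raises it. This makes the non-linear problem elliptic.
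\end{abstract}

\tableofcontents

\section{Introduction}

Solutions of $\square_g\psi=0$ decay on a remarkably wide class of stationary spacetimes. Extending work of Burq \cite{Burq} and Rodnianski--Tao \cite{RT}, Moschidis \cite{Mos} bounded the local energy by a weighted initial energy of higher order:
\begin{equation}\label{log}
E_{loc}(t)\lesssim \{\log(2+t)\}^{-2j}\,E^{(j)}_w(0).
\end{equation}
His theorem covers asymptotically flat spacetimes with non-degenerate horizons, small ergoregion and bounded energy, whatever their trapped null geodesics look like. Examples with stable trapping show that the rate is optimal \cite{Keir,Mos}.

On Kerr, trapping is unstable and decay is polynomial. The proofs of non-linear stability of Schwarzschild and Kerr \cite{DHRT,KS,GKS,Hin} depend on this, and a rate like \eqref{log} is far too slow for their methods. It is natural to ask whether only the methods fail:

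\medskip
\emph{What becomes of logarithmic decay when the wave equation is replaced by the Einstein equations? Does every small perturbation of a stably trapping vacuum black hole still settle down?}
\medskip

We give a negative answer for the simplest stably trapping vacuum black holes with zero cosmological constant.

\begin{thm*}
For all $M>0$, $|a|<M$ and $L>0$, the product of the Kerr black hole of parameters $(M,a)$ with a circle of length $L$ is a limit of smooth, time-periodic vacuum black holes which are not invariant under continuous translations in time or along the circle. In particular, it is not asymptotically stable.
\end{thm*}

Precise statements are given in Section \ref{sec:statement}. We first review the two lines of work that meet here.

\subsection{Stable trapping and the conjectured non-linear instabilities}

Non-linear instability as a consequence of stable trapping has been conjectured for Kerr--AdS by Holzegel--Smulevici \cite{HS}, for ultracompact stars by Keir \cite{Keir}, and for black strings and rings by Benomio \cite{Ben}. These authors proved logarithmic lower bounds for linear scalar waves. The non-linear evidence concerns model equations on a fixed background; see \cite{BCPS} and the references there.

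For a black string, the trapping has an elementary origin. A null geodesic with momentum along the circle projects to a timelike geodesic of Kerr, and such geodesics can be stably bound. This happens for every $L$.

The known mode instabilities are more selective. The Schwarzschild string suffers from the Gregory--Laflamme instability if $L/M$ is large \cite{GL,Col}, and is expected to have no growing modes if $L/M$ is small. Rotating strings are expected to have superradiant modes \cite{CY}. Without a black hole, the flat spacetime $\R^{1+3}\times\mathbb S^1$ is asymptotically stable \cite{HSW}. One might therefore hope that a Schwarzschild black hole remains asymptotically stable when a sufficiently small extra dimension is added. Our theorem shows that it does not.

\subsection{Synchronised hair and a result of Chodosh--Shlapentokh-Rothman}

A massive field does not cross the horizon of Kerr if its frequency equals its azimuthal number times the angular velocity of the horizon. Shlapentokh-Rothman \cite{SR} constructed such \emph{synchronised} Klein--Gordon modes. Herdeiro--Radu \cite{HR} numerically, and Chodosh--Shlapentokh-Rothman \cite{CS} rigorously, continued them to solutions of the Einstein--Klein--Gordon system. There the scalar field is complex, and the metric remains stationary and axisymmetric.

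In vacuum, the hair must be a gravitational wave, so the metric itself loses a symmetry. Solutions of this kind, called black resonators, were found numerically in anti-de Sitter space \cite{DSW} and for six-dimensional Myers--Perry strings \cite{DIMSW}. The synchronisation ansatz that we use comes from these works. We know of no earlier existence proof for vacuum black strings.

\subsection{The main result: time-periodic solutions near every black string}

We construct vacuum metrics whose dependence on $(t,\phi,z)$ is only through the phase
\begin{equation}\label{phase}
kz+m(\phi-\Omega t).
\end{equation}
Here $z$ is the coordinate on the circle, $\Omega$ is the angular velocity of the horizon and $m$ is a large integer. The main obstacle is that the equations reduced by this ansatz are of mixed type in general. For a scalar wave, or for a highly excited gravitational wave, they are hyperbolic inside the potential well. The harmonics produced by the quasilinear terms then lead to a small divisor problem.

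Our main observation is that the gravitational ground state lies strictly \emph{below} the bottom of the classical well. This follows from $\mathrm{Ric}=0$ and holds throughout the subextremal range. At that frequency the reduced equations are elliptic, and no harmonic is resonant. Since $m$ can be any large integer, the resulting bifurcation points are dense in the whole family of black strings.

The solutions also show that the Kerr string is not even locally unique among vacuum black holes with Kaluza--Klein asymptotics and an asymptotically timelike Killing field. The uniqueness theorem of Hollands--Yazadjiev \cite{HY} assumes three commuting Killing fields.

\subsection{Scope of the result}

We disprove \emph{asymptotic} stability. The stronger conjecture of \emph{orbital} instability through a turbulent cascade is not proved here, since our solutions stay close to the background for all time.

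The perturbations are small in weighted norms of arbitrarily high order, with decay rate $r^{-3/4}$; any exponent in $(\frac12,1)$ would do. They are not compactly supported, and we make no claim about that smaller class of data.

\section{Statement of the theorem and sketch of the proof}\label{sec:statement}

\subsection{The background spacetimes}

Let $0\le a<M$ and set
\[
\Delta=r^2-2Mr+a^2=(r-r_+)(r-r_-),\quad \rho^2=r^2+a^2\cos^2\theta,\quad \Pi=(r^2+a^2)^2-a^2\Delta\sin^2\theta .
\]
On $\{r>r_+\}$, with $z\in\R/L\mathbb Z$, the Kerr string is
\begin{equation}\label{kerr}
\mathring g=-N^2dt^2+R^2(d\phi-\varpi\,dt)^2+q+dz^2,
\end{equation}
\[
N^2=\frac{\rho^2\Delta}{\Pi},\qquad R^2=\frac{\Pi\sin^2\theta}{\rho^2},\qquad \varpi=\frac{2Mar}{\Pi},\qquad q=\rho^2\Big(\frac{dr^2}{\Delta}+d\theta^2\Big).
\]
The horizon has angular velocity $\Omega=a/(r_+^2+a^2)$ and surface gravity $\kappa=(r_+-r_-)/(2r_+^2+2a^2)$. Put
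\[
\varphi=\phi-\Omega t,\qquad w=\Omega-\varpi,\qquad X\pm T=\sqrt{r-r_+}\,e^{\pm\kappa t}.
\]
In the coordinates $(T,X,\theta,\varphi,z)$, the metric is smooth on $\{|T|\le|X|\}$. This set consists of two copies of the closed exterior, joined at the bifurcation surface.

We measure initial data $(\bar g,\bar k)$ on $\Sigma=\{T=0\}\simeq\R\times\mathbb S^2\times\mathbb S^1$ in the norms
\[
\|(\bar g,\bar k)\|_n=\sum_{i\le n}\sup_\Sigma\,(1+X^2)^{\frac34+i}\Big(|\nabla^i\bar g|+(1+X^2)|\nabla^i\bar k|\Big),
\]
computed with the metric induced by a fixed string. The data of $\mathring g$ depend continuously on $(M,a)$ in these norms.

To tell spacetimes apart without reference to a gauge, let $\mathcal I(g)$ be the eighth elementary symmetric function of the ten eigenvalues of the curvature operator of $g$ on $2$-forms. This is a scalar polynomial in the Riemann tensor. If $g$ is locally the product of a four-dimensional spacetime with a line, the curvature operator has rank at most six. Hence \emph{$\mathcal I$ vanishes identically on every Kerr string}, boosted or not.

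\subsection{Statement of the existence result}

\begin{thm}\label{thm}
There is a set $\mathcal Z\subset(0,1)$, with no accumulation point in $[0,1)$, for which the following holds. Let $a/M\in(0,1)\setminus\mathcal Z$ and $n\in\mathbb N$. There are constants $\ell,C>0$ such that, for every sufficiently large integer $m$, there is a curve $s\mapsto(k(s),g_s)$, defined for small $|s|$, with $k$ continuous, $|k(s)-m/\ell|\le C$ and $g_0=\mathring g$. Each $g_s$ is a Lorentzian metric on the exterior with $L=2\pi/k(s)$, and:
\begin{enumerate}
\item $g_s$ is smooth and $\mathrm{Ric}(g_s)=0$.
\item $g_s$ has the Killing fields
\[
K=\partial_t+\Omega\,\partial_\phi,\qquad Y=\partial_\phi-\tfrac{m}{k}\,\partial_z .
\]
It depends on $(t,\phi,z)$ only through \eqref{phase}, and is periodic in $t$ with period $2\pi/(m\Omega)$.
\item $g_s$ extends smoothly to $\{|T|\le|X|\}$, and $\{|T|=|X|\}$ is a non-degenerate bifurcate Killing horizon generated by $K$. The level sets of $t$ are Cauchy hypersurfaces of the exterior, all of whose points communicate with the asymptotic region.
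\item The data induced on $\Sigma$ by $g_s$ and by $\mathring g$ differ by $O(|s|)$ in $\|\cdot\|_n$.
\item If $s\ne0$, then $\mathcal I(g_s)\not\equiv0$ and every Killing field of $g_s$ is a linear combination of $K$ and $Y$.
\end{enumerate}
\end{thm}

The Killing field $K-\Omega Y=\partial_t+\frac{m\Omega}{k}\partial_z$ is timelike near infinity. Thus the wave is a rigid pattern travelling around the circle. Observers at rest at infinity see a field that oscillates forever.

\subsection{A corollary of Theorem \ref{thm}}

\begin{cor}[Failure of asymptotic stability]\label{cor}
Let $M>0$, $|a|<M$, $L>0$, $n\in\mathbb N$ and $\varepsilon>0$ be arbitrary. There are smooth vacuum initial data on $\Sigma$, with asymptotic circle length $L$, which are $\varepsilon$-close in $\|\cdot\|_n$ to those of the $(M,a,L)$ string, and whose maximal development $g$ has the following property. The exterior is periodic in time, has exactly two independent Killing fields, and satisfies, for some $r_1<\infty$ and $c>0$,
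\begin{equation}\label{nodecay}
\sup_{\{t=t_0\}\cap\{r\le r_1\}}|\mathcal I(g)|=c\qquad\text{for all }t_0 .
\end{equation}
In particular, there is no gauge in which $g$ converges in $C^2$ on $\{r\le r_1\}$ to a Kerr string as $t\to\infty$.
\end{cor}

Taking the product with a compact Ricci-flat manifold gives non-decaying perturbations in every higher dimension.

\subsection{Sketch of the proof of Theorem \ref{thm}}

\textbf{\emph{The reduced equations:}} Replacing $t$ by an imaginary variable turns the horizon into a smooth axis of rotation. In a harmonic gauge, the Einstein equations become $\A_2H+\mathcal Q(H)=0$, where $\A_2$ is the Lichnerowicz operator. We expand $H$ in the harmonics $j\in\mathbb Z$ of the phase \eqref{phase}.

\smallskip
\textbf{\emph{The high frequency components:}} On the first harmonic, $\A_2$ is a Schr\"odinger operator with potential $k^2-m^2V$. The function $V$ has a non-degenerate maximum $\ell^{-2}$, which corresponds to a stably trapped null geodesic. The bottom of the spectrum is
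\[
k^2-m^2\ell^{-2}+m\,(b_1+b_2-4\sigma)+o(m).
\]
Here $b_1+b_2$ is the zero-point energy of the well, and $\sigma$ is the rate at which the polarisation rotates along the orbit. The vacuum equations imply $b_1^2+b_2^2=2\sigma^2$, so the bracket is negative. A zero mode therefore appears at some $k>m/\ell$, which is exactly the range in which the reduced system is elliptic. The higher harmonics are then coercive. A similar competition between spin and confinement underlies the Nielsen--Olesen mode in gauge theory \cite{NO}.

\smallskip
\textbf{\emph{The zero frequency component:}} We show directly that $\A_2$ is invertible on this component when $a=0$. Analyticity in $a$ extends this to all $a/M$ outside a discrete set, which suffices for Corollary \ref{cor}.

\smallskip
\textbf{\emph{The bifurcation argument:}} We bifurcate from a simple eigenvalue, as in \cite{CR}. The same estimates, applied to $1$-forms, show that the gauge condition holds.

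\subsection{Outline of the paper}

Section \ref{sec:reduced} sets up the equations, and Section \ref{sec:orbit} studies the trapped orbit. Sections \ref{sec:high} and \ref{sec:zero} contain the linear estimates. Theorem \ref{thm} and Corollary \ref{cor} are proved in Sections \ref{sec:proof} and \ref{sec:cor}.

\section{Notational conventions and the reduced equations}\label{sec:reduced}

Constants may depend on $(M,a)$. In Section \ref{sec:high}, they are independent of the azimuthal number unless we say otherwise. We write $\B=O(r^{-b})$ for a smooth tensor whose $i$-th derivatives are $O(r^{-b-i})$. We may assume that $n\ge10$.

\subsection{The complex section}

Following \cite{BMY}, we substitute $t=-i\tau$ at fixed $\varphi$. Let $\mathcal N=\R^2\times\mathbb S^2\times\mathbb S^1$, with $\zeta=\sqrt{r-r_+}\,e^{i\kappa\tau}$ as a complex coordinate on $\R^2$. Define
\begin{align*}
G&=N^2d\tau^2+R^2(d\varphi-iw\,d\tau)^2+q+dz^2,\\
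\hat G&=N^2d\tau^2+R^2d\varphi^2+q+dz^2 .
\end{align*}
The value of $\kappa$ excludes a conical singularity at $\zeta=0$. Moreover, $w$ is a smooth multiple of $r-r_+$, so $\omega=w\,d\tau$ is a smooth $1$-form. Thus $\hat G$ is a smooth complete Riemannian metric of bounded geometry, and $G$ is a smooth, complex, Ricci-flat metric.

Let $\hat e_0,\dots,\hat e_4$ be the $\hat G$-orthonormal frame along $\partial_\tau,\partial_r,\partial_\theta,\partial_\varphi,\partial_z$. The smooth bundle map $P=\mathrm{Id}+i\,\omega\otimes\partial_\varphi$ satisfies $G(P\cdot,P\cdot)=\hat G$. \emph{We identify each tensor with its pullback by $P$, and compute norms with $\hat G$.} Up to factors of $i$, its components in the frame $\hat e_\alpha$ are then its components in the orthonormal frame of \eqref{kerr} adapted to the level sets of $t$.

The commutators of the frames $P\hat e_\alpha$ and $\hat e_\alpha$ differ only by the terms $iRN^{-1}\hat e_A(w)\,\hat e_3$, $A=1,2$. Write $\Phi=\Lie_{\partial_\varphi}$. By the Koszul formula, the connections of $G$ and $\hat G$ are related by
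\begin{equation}\label{conn}
\nabla=\hn+i\,\omega\otimes\Phi+\B,\qquad \B=O(r^{-3}).
\end{equation}
Define, on $1$-forms and on symmetric $2$-tensors respectively,
\[
\A_1=-\nabla^\alpha\nabla_\alpha,\qquad (\A_2H)_{\alpha\beta}=-\nabla^\gamma\nabla_\gamma H_{\alpha\beta}-2\,\mathrm{Riem}_{\alpha\gamma\beta\delta}H^{\gamma\delta}.
\]
The vector dual to $\omega$ is $wN^{-2}\partial_\tau$, with $wN^{-2}$ smooth and bounded. On $\tau$-invariant tensors, $\hn_{\partial_\tau}$ is an algebraic operator of size $O(r^{-2})$. Hence, on such tensors and for $p=1,2$,
\begin{equation}\label{form}
\A_p=\hn^*\hn+|\omega|^2\Phi^2+\B_1\cdot\hn+\B_2\Phi+\B_3,
\end{equation}
with $\B_1,\B_2=O(r^{-2})$ and $\B_3=O(r^{-3})$. Since $G$ is a product, $\A_p=\A_p'-\partial_z^2$, where $\A_p'$ contains no $z$-derivatives and preserves the number of $z$-indices of a tensor.

\subsection{Symmetries and function spaces}

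Fix $m\ge1$ and $k>0$, and let $z\in\R/(2\pi/k)\mathbb Z$. Consider the reflections
\[
\iota_1:\theta\mapsto\pi-\theta,\qquad \iota_2:(\tau,\varphi,z)\mapsto(-\tau,-\varphi,-z),\qquad \iota_3:\tau\mapsto-\tau .
\]
We call a tensor $H$ \emph{admissible} if it is invariant under $\partial_\tau$ and $Y=\partial_\varphi-\frac mk\partial_z$, and
\[
\iota_1^*H=\iota_2^*H=\iota_3^*\overline H=H .
\]
The metric $G$ is admissible, and the identification by $P$ preserves admissibility. An admissible tensor decomposes as $H=\sum_jH_j$, where
\[
\partial_zH_j=ijk\,H_j,\qquad \Phi H_j=ijm\,H_j,\qquad H_{-j}=\iota_2^*H_j .
\]
Write $H_\perp=H-H_0$. We give the circle measure $1$, and set
\[
\|H\|_{W^n_\beta}=\sum_{i\le n}\|r^{\beta+i-3/2}\hn^iH\|_{L^2}.
\]
With $\gamma=n+3$, define real Banach spaces of admissible tensors by
\[
\mathcal X^n=\{H_0\in W^{n+2}_{3/4},\ r^\gamma H_\perp\in H^{n+2}\},\qquad
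\mathcal Y^n=\{H_0\in W^{n}_{11/4},\ r^\gamma H_\perp\in H^{n}\}.
\]
We keep the same $\gamma$ in $\mathcal X^{n-1}$ and $\mathcal Y^{n-1}$. In terms of frame components and the variable $kz$, these spaces do not depend on $k$, and our operators are polynomial in $k$. By Sobolev's inequality,
\begin{equation}\label{sob}
|\hn^iH|\lesssim r^{-3/4-i}\|H\|_{\mathcal X^n}\qquad(i\le n-1).
\end{equation}

\subsection{The gauge-fixed equation}

For $G'=G+H$, let $\xi^\gamma=G'^{\alpha\beta}(\Gamma'-\Gamma)^\gamma_{\alpha\beta}$. As in \cite{DeT,AKW}, we study
\begin{equation}\label{eq}
2\,\mathrm{Ric}(G')-\Lie_\xi G'=\A_2H+\mathcal Q(H)=0 .
\end{equation}
Here $\mathcal Q(H)$ is a sum of contractions of $H\,\nabla^2H$, $\nabla H\,\nabla H$ and $\mathrm{Riem}\,H\,H$, with coefficients analytic in $H$. These identities are algebraic, so they hold for complex metrics.

\begin{lem}\label{lem:Q}
$\mathcal Q$ is an analytic map from a neighbourhood of $0$ in $\mathcal X^n$ to $\mathcal Y^n$. It depends analytically on $k$ and vanishes to second order at $0$.
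\end{lem}
\begin{proof}
On admissible tensors $\Phi=\frac mk\partial_z$, so \eqref{conn} is an operator with bounded coefficients. Also $\Phi H_0=0$, so each derivative of $H_0$ gains a factor $r^{-1}$. The usual product estimates give $\mathcal Q(H_0)\in W^n_{11/4}$, and $\mathcal Q(H_0)$ is independent of $z$. Each term of $\mathcal Q(H)-\mathcal Q(H_0)$ contains a factor of $H_\perp$ or its derivatives, and so lies in $r^{-\gamma}H^n$. The $z$-average of such a term lies in $W^n_{11/4}$, because $\gamma\ge n+\frac54$. These estimates are multilinear, which gives analyticity.
\end{proof}

\section{The synchronised trapped orbit}\label{sec:orbit}

In this section $0<a<M$, and we work with the Lorentzian metric $\mathring g$. Define
\[
V=-\mathring g^{-1}(d\varphi,d\varphi)=|\omega|^2-R^{-2}.
\]
Using the standard form of the inverse Kerr metric and $a=\Omega(r_+^2+a^2)$, we find
\begin{equation}\label{V}
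V=\frac1{\rho^2}\bigg[\Omega^2\,\frac{(r-r_+)(r+r_+)^2}{r-r_-}-\Big(\frac1{\sin\theta}-a\Omega\sin\theta\Big)^2\bigg].
\end{equation}

\begin{lem}\label{lem:V}
As a function of $(r,\theta)$, $V$ has a unique point of global maximum $p_0=(r_0,\frac\pi2)$, with $r_0>r_+$. The maximum is non-degenerate, and its value $\ell^{-2}$ exceeds $\Omega^2$.
\end{lem}
\begin{proof}
We have $0<a\Omega<\frac12$. Thus both $\rho^2$ and the last square in \eqref{V} have non-degenerate global minima in $\theta$ at $\frac\pi2$. It is therefore enough to study the equator. There $V<0$ at $r=r_+$, and $V=\Omega^2(1+2M/r+O(r^{-2}))$ at infinity. So a maximum $\ell^{-2}>\Omega^2$ is attained.

The function $r^2(r-r_-)(\ell^{-2}-V(r,\frac\pi2))$ is a cubic polynomial which is non-negative on $[r_+,\infty)$ and positive at $r_+$. Its zeros in that interval have even multiplicity. Hence there is exactly one, and it is double. The mixed second derivative of $V$ vanishes at $p_0$ by symmetry.
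\end{proof}

The covector $d\varphi+\ell^{-1}dz$ at $p_0$ is null, and generates the stably trapped geodesic on which our waves will concentrate. Choose multiples $y_1,y_2$ of $r-r_0$ and $\theta-\frac\pi2$ that are orthonormal at $p_0$. Then, for some $b_1,b_2>0$,
\begin{equation}\label{taylor}
\ell^{-2}-V=b_1^2y_1^2+b_2^2y_2^2+O(|y|^3).
\end{equation}
Since $|\omega|$ is bounded and tends to $\Omega$ at infinity, we also have, globally,
\begin{equation}\label{lower}
\ell^{-2}-V\ge c\min\{|y|^2,1\}\,(1+R^{-2}).
\end{equation}

Let $U$ be the Killing field, a constant combination of $\partial_t$ and $\partial_\phi$, that equals $\operatorname{grad}\varphi$ at $p_0$. It is timelike there. Near $p_0$, choose an invariant orthonormal frame $f_0,\dots,f_4$ with $f_0$ parallel to $U$ and with $f_1,f_2,f_4$ along $\partial_r,\partial_\theta,\partial_z$.

\begin{lem}\label{lem:spin}
At $p_0$, the endomorphism $\nabla U$ is an infinitesimal rotation of the $(f_1,f_3)$-plane. Its rate $\sigma>0$ satisfies
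\begin{equation}\label{key}
b_1^2+b_2^2=2\sigma^2 .
\end{equation}
\end{lem}
\begin{proof}
Let $\mathsf G(y)$ be the Gram matrix of $\partial_t,\partial_\phi$. Let $u$ and $\mathsf G(0)u$ be the constant coefficient vectors of $U$ and $d\varphi$. Put $F=\mathring g(U,U)=u\cdot\mathsf Gu$, and note that $-V=\mathsf G(0)u\cdot\mathsf G^{-1}\mathsf G(0)u$. Differentiating at $y=0$, for $A=1,2$, gives
\begin{equation}\label{dV}
\partial_AV=\partial_AF,\qquad -\partial_A^2V=-\partial_A^2F+2\,(\partial_A\mathsf G\,u)\cdot\mathsf G^{-1}(\partial_A\mathsf G\,u).
\end{equation}
Hence $\nabla_UU=-\frac12\operatorname{grad}F=0$ at $p_0$. The antisymmetric map $\nabla U$ also annihilates $f_4$, and annihilates $f_2$ by equatorial symmetry. So it is a rotation of the $(f_1,f_3)$-plane, at some rate $\sigma\ge0$.

If $Z$ is a Killing field commuting with $U$, then $\partial_A\mathring g(U,Z)=2\mathring g(\nabla_AU,Z)$. The last term of \eqref{dV} is therefore $8\sigma^2$ for $A=1$ and $0$ for $A=2$. Since $p_0$ is a critical point of $F$ and $\mathring g$ is Ricci-flat, Bochner's identity gives
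\[
\partial_1^2F+\partial_2^2F=\square F=2\,\nabla_\alpha U_\beta\nabla^\alpha U^\beta=4\sigma^2 .
\]
Summing \eqref{dV} over $A$ yields $2(b_1^2+b_2^2)=-4\sigma^2+8\sigma^2$. This is \eqref{key}, and it shows that $\sigma>0$.
\end{proof}

Set
\[
E_p=b_1+b_2-2p\sigma\quad(p=1,2),\qquad d=2\min\{b_1,b_2,\sigma\}.
\]
By \eqref{key}, $b_1+b_2\le2\sigma$. Therefore
\begin{equation}\label{signs}
E_2\le-2\sigma\le-d<0,\qquad E_1-E_2=2\sigma\ge d .
\end{equation}

\section{Estimates for the high frequency components}\label{sec:high}

We adjust the identification of Section \ref{sec:reduced} by a boost in the $(0,3)$-plane, supported near $p_0$, so that tensors close to $p_0$ are represented by their components in the frame $f_\alpha$ (up to factors of $i$ for the index $0$). We take the boost parameter to be a function of $(r,\theta)$ that is even under $\iota_1$. This preserves admissibility, the function spaces and the form \eqref{form}. The $L^2$ product below refers to the adjusted identification.

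\subsection{The bottom of the spectrum}

For an integer $\mu\ge1$, consider
\[
\mathcal P_{p,\mu}=\mu^{-1}\big(\A_p'+\mu^2\ell^{-2}\big)
\]
on $\tau$-invariant tensors over $\R^2\times\mathbb S^2$ with $\Phi H=i\mu H$. The indices still range over five values.

Near $p_0$, write $H=e^{i\mu\varphi}u(y)$ in the frame $f_\alpha$. As $\square\varphi=0$, the operator acts on $u$ as
\begin{equation}\label{local}
\mu^{-1}\big(-\Delta_q+B^A(y)\partial_A+B^0(y)\big)+\mu(\ell^{-2}-V)+S(y).
\end{equation}
Here $B^A$, $B^0$ and $S=-2i\nabla_{\operatorname{grad}\varphi}$ are smooth matrices independent of $\mu$. Since the frame is invariant, $\nabla_Uf_\alpha=\nabla_{f_\alpha}U$. By Lemma \ref{lem:spin}, $S(0)$ is Hermitian, with eigenvalues $2\mathsf s\sigma$ for the integers $|\mathsf s|\le p$. For $p=2$, the lowest eigenvalue is simple, with eigenvector $(f^1\pm if^3)^{\otimes2}$ for one choice of sign.

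The model operator
\[
\mathcal P^0=-\mu^{-1}\Delta_y+\mu(b_1^2y_1^2+b_2^2y_2^2)+S(0)
\]
on $\R^2$ has eigenvalues $(2n_1+1)b_1+(2n_2+1)b_2+2\mathsf s\sigma$, $n_1,n_2\ge0$. The lowest is $E_p$. For $p=2$ it is simple, and the next is $E_2+d$.

Let $u_\mu$ be the $L^2$-normalisation of
\begin{equation}\label{gauss}
\chi(\mu^{2/5}|y|)\,e^{-\mu(b_1y_1^2+b_2y_2^2)/2}\,e^{i\mu\varphi}\,(f^1\pm if^3)^{\otimes2},
\end{equation}
where $\chi$ is a real cut-off equal to $1$ near $0$ and supported in $(-1,1)$.

\begin{lem}\label{lem:harm}
As $\mu\to\infty$, uniformly over smooth compactly supported $H$,
\begin{align}
\re\langle\mathcal P_{p,\mu}H,H\rangle&\ge(E_p-o(1))\|H\|^2,\label{h1}\\
\re\langle\mathcal P_{2,\mu}H,H\rangle+d\,|\langle H,u_\mu\rangle|^2&\ge(E_2+d-o(1))\|H\|^2.\label{h2}
\end{align}
Moreover, $\|(\mathcal P_{2,\mu}-E_2)u_\mu\|=o(1)$.
\end{lem}
\begin{proof}
We use the localisation method of \cite{Sim}. Choose functions of $(r,\theta)$ with $\chi_1^2+\chi_2^2=1$ and $|\hn\chi_i|\lesssim\mu^{2/5}$, such that $\chi_1=1$ for $|y|\le\mu^{-2/5}$ and $\chi_1=0$ for $|y|\ge2\mu^{-2/5}$. By \eqref{form} and $\sum_i\chi_i\,d\chi_i=0$,
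\begin{equation}\label{ims}
\langle\mathcal P_{p,\mu}H,H\rangle=\sum_i\langle\mathcal P_{p,\mu}\chi_iH,\chi_iH\rangle+O(\mu^{-1/5})\|H\|^2 .
\end{equation}

\emph{Away from the orbit.} Let $H'=\chi_2H$. The operator $\hn_{\partial_\varphi}-\Phi$ is algebraic and bounded, so $|\hn H'|\ge(\mu-C)R^{-1}|H'|$. In \eqref{form}, the $\B_1$-term is bounded by $\mu^{-1}\|\hn H'\|^2+C\mu\|H'\|^2$, and the $\B_2$- and $\B_3$-terms by $C\mu\|H'\|^2$. Using \eqref{lower}, we obtain
\[
\re\langle\mathcal P_{p,\mu}H',H'\rangle\ge\int\big\{\mu(\ell^{-2}-V)-C(1+R^{-2})\big\}|H'|^2\ge c\mu^{1/5}\|H'\|^2 .
\]

\emph{Near the orbit.} On the support of $\chi_1H=e^{i\mu\varphi}u$, we have $\mu|y|^3=O(\mu^{-1/5})$ and $S(y)-S(0)=O(\mu^{-2/5})$. The metric and the volume density are constant up to a factor $1+O(\mu^{-2/5})$. The first order terms in \eqref{local} contribute $O(\mu^{-1/2})(\mu^{-1}\|\partial u\|^2+\|u\|^2)$. Hence, normalising the measure $dy$ suitably,
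\[
\re\langle\mathcal P_{p,\mu}\chi_1H,\chi_1H\rangle\ge(1-o(1))\langle\mathcal P^0u,u\rangle-o(1)\|u\|^2 .
\]
With \eqref{ims}, this proves \eqref{h1}. It also proves \eqref{h2}, because $\langle H,u_\mu\rangle=\langle\chi_1H,u_\mu\rangle$ and $u_\mu$ is $o(1)$-close in $L^2$ to the ground state of $\mathcal P^0$.

Finally, \eqref{gauss} is concentrated at the scale $|y|\sim\mu^{-1/2}$. By \eqref{taylor}, each term in the difference between \eqref{local} and $\mathcal P^0$ contributes $O(\mu^{-1/2})$ when applied to $u_\mu$. The errors from the cut-off are exponentially small.
\end{proof}

\subsection{Ellipticity and the bifurcation point}

From now on we parametrise $k$ by
\begin{equation}\label{k}
k^2=m^2\ell^{-2}+m\lambda,\qquad \lambda\in I=\big[-E_2-\tfrac d4,\,-E_2+\tfrac d4\big].
\end{equation}
By \eqref{signs}, $\lambda>0$. Thus $k>m/\ell>m\Omega$, and $k=m/\ell+O(1)$.

\begin{lem}\label{lem:ell}
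Fix $m$. There is a smooth compactly supported function $\chi_0(r)\ge0$ such that, for all $\lambda\in I$, the operator $\A_p$ agrees on admissible tensors with a uniformly strongly elliptic operator on $\mathcal N$, with scalar principal symbol
\begin{equation}\label{symbol}
|\eta|^2-\tfrac{m^2}{k^2}|\omega|^2\eta_z^2+\chi_0\,\eta(Y)^2,\qquad\eta\in T^*\mathcal N .
\end{equation}
\end{lem}
\begin{proof}
Replace $\Phi$ by $\frac mk\partial_z$ in \eqref{form}, and add $-\chi_0\Lie_Y^2$. Neither change affects admissible tensors.

For large $r$ we have $\frac mk|\omega|\le\ell|\omega|\le1-c$, so the first two terms of \eqref{symbol} are uniformly positive definite. At any point off the axis, on the hyperplane $\eta(Y)=0$, these terms equal
\[
\eta(\hat e_0)^2+\eta(\hat e_1)^2+\eta(\hat e_2)^2+\big(1-\tfrac{m^2}{k^2}V\big)\eta_z^2 .
\]
This is positive definite on the hyperplane, since $V\le\ell^{-2}<k^2/m^2$. On the axis, $\eta(Y)=0$ forces $\eta_z=0$, and the two terms equal $|\eta|^2$. By compactness, it suffices to take $\chi_0$ large on a large compact set.
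\end{proof}

Let $\mathbf u=\sqrt2\,\re(e^{ikz}u_m)$. This tensor is admissible and has norm $1$, and $\langle H,\mathbf u\rangle$ is real for admissible $H$. Define
\[
\A^\sharp=\A_2+md\,\langle\,\cdot\,,\mathbf u\rangle\,\mathbf u .
\]

\begin{prop}\label{prop:high}
The following hold if $m$ is sufficiently large.
\begin{enumerate}
\item For every $\lambda\in I$ and every $i\ge0$, the operators $\A_1$ and $\A^\sharp$ are isomorphisms $r^{-\gamma}H^{i+2}\to r^{-\gamma}H^i$ on admissible tensors with $H_0=0$.
\item The real analytic function $f(\lambda)=md\,\langle(\A^\sharp)^{-1}\mathbf u,\mathbf u\rangle-1$ has a simple zero $\lambda_0$ in the interior of $I$.
\item At $\lambda=\lambda_0$, the tensor $\dot H=md\,(\A^\sharp)^{-1}\mathbf u$ contains only the harmonics $j=\pm1$ and has no $z$-components. It satisfies $\|\dot H-\mathbf u\|_{L^2}=o(1)$ as $m\to\infty$.
\end{enumerate}
\end{prop}
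\begin{proof}
On the harmonic $j\ge1$, \eqref{k} gives
\[
\A_p=jm\,(\mathcal P_{p,jm}+j\lambda).
\]
By \eqref{signs}, we have
\[
E_1+j\lambda\ge\tfrac34d\ \ (j\ge1),\qquad E_2+j\lambda\ge\tfrac12d\ \ (j\ge2),\qquad E_2+d+\lambda\ge\tfrac34d .
\]
We apply Lemma \ref{lem:harm} with $\mu=jm\ge m$, so its errors are small uniformly in $j$. Negative $j$ are related to positive $j$ by $\iota_2$. Summing over $j\neq0$, we find that $\A\in\{\A_1,\A^\sharp\}$ satisfies
\[
\re\langle\A H,H\rangle\ge\tfrac14md\,\|H\|^2 .
\]
Combine this with G\aa rding's inequality, which holds by Lemma \ref{lem:ell} with constants depending on $m$. It follows that $\A$ is coercive on $H^1$. The Lax--Milgram theorem and elliptic regularity show that $\A:H^{i+2}\to H^i$ is an isomorphism.

Conjugation by $r^\gamma$ changes $\A$ by a first order operator with coefficients $O(r^{-1})$ and by an operator of finite rank. Both are compact. So $\A$ has index $0$ on the weighted spaces. It is injective there, since they are contained in the unweighted ones. This proves (1).

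Let $\mathcal R=(\mathcal P_{2,m}+\lambda+d\langle\cdot,u_m\rangle u_m)^{-1}$. By \eqref{h2}, $\mathcal R$ is bounded on $L^2$ uniformly in $m$ and $\lambda$. The last assertion of Lemma \ref{lem:harm} then gives
\[
\mathcal Ru_m=(E_2+d+\lambda)^{-1}u_m+o(1).
\]
Since $f=d\langle\mathcal Ru_m,u_m\rangle-1$ and $\partial_\lambda\mathcal R=-\mathcal R^2$, we obtain, uniformly on $I$,
\[
f(\lambda)=\frac d{E_2+d+\lambda}-1+o(1),\qquad f'(\lambda)=-\frac d{(E_2+d+\lambda)^2}+o(1).
\]
This proves (2), with $\lambda_0=-E_2+o(1)$, and the estimate in (3). The remaining claims hold because $\A^\sharp$ preserves $|j|$ and the number of $z$-indices.
\end{proof}

\section{Estimates for the zero frequency component}\label{sec:zero}

Tensors in this section are invariant under $\partial_\tau$, $\partial_\varphi$ and $\partial_z$. On them, \eqref{form} reduces to $\hn^*\hn+\B_1\cdot\hn+\B_3$. For large $r$, this is a system on $\R^3$ asymptotic to the flat Laplacian. We use the standard fact \cite{Bar} that an elliptic operator of this form is Fredholm $W^{i+2}_\beta\to W^i_{\beta+2}$ for $0<\beta<1$, with the same index as $\hn^*\hn$. The latter is an isomorphism in this range. In particular, the maximum principle for $|H|^2$ shows that decaying solutions of $\hn^*\hn H=0$ vanish.

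\begin{prop}\label{prop:zero}
There is a set $\mathcal Z\subset(0,1)$, with no accumulation point in $[0,1)$, such that the following holds for $a/M\in[0,1)\setminus\mathcal Z$ and all $i\ge 0$. The operators $\A_1,\A_2:W^{i+2}_{3/4}\to W^i_{11/4}$ are isomorphisms on admissible tensors independent of $z$.
\end{prop}
\begin{proof}
We work on the complex space of tensors fixed by $\iota_1$ and $\iota_2$. The remaining reality condition is preserved by the operators, and hence by their inverses.

Fix $M$ and use the coordinates $(\zeta,\theta,\varphi)$ for all $a$. The weighted spaces are then independent of $a$, and the operators form analytic Fredholm families of index $0$ for $|a|<M$. Their kernels do not depend on $i$. By the analytic Fredholm theorem, it suffices to prove injectivity at $a=0$.

There $G=\hat G$ is the product of the Riemannian Schwarzschild metric with a circle. The operator $\A_1$, and $\A_2$ on components with a $z$-index, equal $\hn^*\hn$. The remaining components are treated in Lemma \ref{lem:schw}.
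\end{proof}

The operator in the next lemma has a negative eigenvalue \cite{GPY}, so we must treat the spherically symmetric part separately.

\begin{lem}\label{lem:schw}
Let $H=O(r^{-3/4})$ be a real symmetric $2$-tensor on the four-dimensional Riemannian Schwarzschild manifold, invariant under $\partial_\tau$, $\partial_\varphi$, $\iota_1$ and $\iota_2$. If $\A_2H=0$, then $H=0$.
\end{lem}
\begin{proof}
The metric is Ricci-flat, so the trace and the divergence of $H$ are annihilated by $\nabla^*\nabla$. They decay, and hence vanish. In particular, $H$ solves the linearised vacuum equations.

Set $\alpha=2M/r$ and $c=\sqrt{1-\alpha}$. The sectional curvatures of the planes $(01)$ and $(23)$ are $\alpha/r^2$, and those of the other coordinate planes are $-\alpha/(2r^2)$. Integration by parts is allowed, since $\frac34>\frac12$. It gives
\begin{equation}\label{Q}
\int|\nabla H|^2-2\,\mathrm{Riem}(H,H)=0 .
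\end{equation}
Let $\mathcal T(r)$ be the integral over the unit sphere of
\[
r^2\big(|\nabla_2H|^2+|\nabla_3H|^2-2\,\mathrm{Riem}(H,H)\big).
\]
If $\mathcal T\ge0$ for all $r$, then \eqref{Q} gives $\nabla_1H=0$, and so $H=0$ by decay.

We may assume that $H$ has a definite parity under $\iota_3$ and a definite total angular momentum $l$. Below, $A,B\in\{2,3\}$, while $D$ and $\|\cdot\|$ are the connection and the $L^2$ norm of the unit sphere.

\smallskip
\emph{The odd part.} By $\iota_2$-invariance, the only component is $H_{03}$. With $\eta_A=H_{0A}$, we have
\[
\mathcal T=2\|D\eta\|^2+2(c^2-\alpha)\|\eta\|^2\ge0,
\]
because $\|D\eta\|\ge\|\eta\|$ for all $1$-forms on the sphere.

\smallskip
\emph{The even part, $l\ge1$.} Now $H$ is invariant under $\varphi\mapsto-\varphi$, so it is built from the Legendre polynomial of degree $l$. Invariance under $\iota_1$ excludes $l=1$. Thus $\Lambda=l(l+1)\ge6$.

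Let $\eta_A=H_{1A}$, and let $\chi$ be the trace-free part of $H_{AB}$. Write the remaining, diagonal, part of $H$ as
\[
\tfrac12v_1\operatorname{diag}(1,1,-1,-1)+\tfrac1{\sqrt2}v_2\operatorname{diag}(-1,1,0,0),
\]
and put $\psi=v_1+v_2/\sqrt2$. The angular derivatives are
\begin{gather*}
r\nabla_CH_{00}=D_CH_{00},\qquad r\nabla_CH_{11}=D_CH_{11}-2c\,\eta_C,\\
r\nabla_CH_{1A}=D_C\eta_A+c(\psi\,\delta_{CA}-\chi_{CA}),\qquad
r\nabla_CH_{AB}=D_CH_{AB}+c(\delta_{CA}\eta_B+\delta_{CB}\eta_A).
\end{gather*}
The curvature term is
\[
2r^2\,\mathrm{Riem}(H,H)=\alpha\big(4v_1^2-2v_2^2+2|\eta|^2-2|\chi|^2\big).
\]
The operator $D^*D$ equals $\Lambda$, $\Lambda-1$ and $\Lambda-4$ on scalars, $1$-forms and trace-free tensors respectively. Therefore
\begin{align*}
\mathcal T={}&(\Lambda-4\alpha)\|v_1\|^2+(\Lambda+2\alpha)\|v_2\|^2+4c^2\|\psi\|^2+(2\Lambda-2+10c^2-2\alpha)\|\eta\|^2\\
&+(\Lambda-2)\|\chi\|^2+8c\int\big(\psi\operatorname{div}\eta-\chi\cdot D\eta\big).
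\end{align*}
We have $\|\operatorname{div}\eta\|^2=\Lambda\|\eta\|^2$, and the symmetric trace-free part of $D\eta$ has squared norm $\frac12(\Lambda-2)\|\eta\|^2$. The two terms containing $\chi$ are thus at least $-8c^2\|\eta\|^2$. By Cauchy--Schwarz, the first two terms are at least $\frac2{3\Lambda}(\Lambda-4\alpha)(\Lambda+2\alpha)\|\psi\|^2$. Hence
\[
\mathcal T\ge\tfrac23\Big(\Lambda+6-8\alpha-\frac{8\alpha^2}\Lambda\Big)\|\psi\|^2+2(\Lambda-2\alpha)\|\eta\|^2-8c\sqrt\Lambda\,\|\psi\|\|\eta\| .
\]
This quadratic form is non-negative provided that
\[
\Big(\Lambda+6-8\alpha-\frac{8\alpha^2}\Lambda\Big)\Big(1-\frac{2\alpha}\Lambda\Big)\ge12(1-\alpha).
\]
The left side increases with $\Lambda$. At $\Lambda=6$ it equals $12(1-\alpha)+\frac43\alpha^2+\frac49\alpha^3$. So $\mathcal T\ge0$.

\smallskip
\emph{The even part, $l=0$.} Write $H=2\operatorname{diag}(h_0,h_1,h_2,h_2)$. Subtracting the Lie derivative of the metric along $rh_2\partial_r$ removes the angular part. By the linearised Birkhoff theorem, what remains is a variation $\dot M$ of the mass plus a constant rescaling of $\tau$. The rescaling vanishes by decay. This gives
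\[
h_0=\frac{Mh_2-\dot M}{r-2M},\qquad h_0+h_1=(rh_2)' .
\]
Since $H$ is trace-free, $(rh_2)'=-2h_2$, so $h_2$ is a multiple of $r^{-3}$. Boundedness of $h_0$ at $r=2M$ gives $\dot M=Mh_2(2M)$, and then $h_0(2M)=-\frac32h_2(2M)$. On the other hand, smoothness at $\zeta=0$ requires $h_0=h_1$ there, so $h_0(2M)=-h_2(2M)$. Hence $h_2=0$ and $\dot M=0$, and $H=0$.
\end{proof}

\section{Proof of Theorem \ref{thm}}\label{sec:proof}

Fix $a/M\in(0,1)\setminus\mathcal Z$ and a large $m$. Constants may now depend on $m$. By Propositions \ref{prop:high} and \ref{prop:zero}, for every $\lambda\in I$ the operators
\begin{equation}\label{iso}
\A^\sharp:\mathcal X^n\to\mathcal Y^n,\qquad \A_1:\mathcal X^{n-1}\to\mathcal Y^{n-1}
\end{equation}
are isomorphisms.

\subsection{Solution of the gauge-fixed equation}

By Lemma \ref{lem:Q} and the implicit function theorem, the equation
\[
\A^\sharp H+\mathcal Q(H)=s\,md\,\mathbf u
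\]
has a small solution $H(s,\lambda)\in\mathcal X^n$, analytic near $(0,\lambda_0)$, with $H(0,\lambda)=0$. It solves \eqref{eq} precisely when $\langle H,\mathbf u\rangle=s$. The function
\[
s^{-1}\langle H(s,\lambda),\mathbf u\rangle-1
\]
is real analytic, and equals $f(\lambda)$ at $s=0$. Since $\lambda_0$ is a simple zero of $f$, this function vanishes along an analytic curve $\lambda(s)$ through $\lambda_0$. We define $k(s)$ by \eqref{k}, and obtain solutions of \eqref{eq} with
\begin{equation}\label{exp}
H(s)=s\dot H+O_{\mathcal X^n}(s^2).
\end{equation}

To see that $H(s)$ is smooth, replace $\Phi$ by $\frac mk\partial_z$ in \eqref{conn} and add $-\chi_0\Lie_Y^2H=0$ to \eqref{eq}. For small $s$, the real part of the principal symbol is close to \eqref{symbol}. So the resulting quasilinear system is strongly elliptic, and elliptic regularity applies.

\subsection{The gauge condition}

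For $G'=G+H(s)$, equation \eqref{eq} and the contracted Bianchi identity give
\[
\nabla'^\alpha\nabla'_\alpha\xi_\beta+\mathrm{Ric}(G')_\beta{}^\alpha\,\xi_\alpha=0 .
\]
The $1$-form $\xi$ is admissible and belongs to $\mathcal X^{n-1}$. By the product estimates of Lemma \ref{lem:Q}, the operator on the left differs from $-\A_1$ by $O(|s|)$ as a map $\mathcal X^{n-1}\to\mathcal Y^{n-1}$. By \eqref{iso}, $\xi=0$ for small $s$. Thus $\mathrm{Ric}(G')=0$.

\subsection{The Lorentzian metric}

The coefficients of $G'$ in the coordinates $(\tau,r,\theta,\varphi,z)$ are independent of $\tau$. Since $\iota_3^*\overline{G'}=G'$, those with exactly one $\tau$-index are imaginary and the others are real. The substitution $\tau=it$ therefore gives a real tensor $g_s$. It is Ricci-flat, because the substitution is a constant linear change of a variable on which nothing depends.

By \eqref{sob}, $g_s-\mathring g=O(|s|)$ uniformly in the orthonormal frame of \eqref{kerr}. So $g_s$ is Lorentzian. The invariance of $G'$ under $\partial_\tau$ and $Y$ becomes the invariance of $g_s$ under $K$ and $Y$. This proves (1) and (2).

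Next, express $G'$ in the coordinates $(\zeta,\bar\zeta)$ on $\R^2$. By rotation invariance and Whitney's theorem on even functions \cite{Wh}, each component is one of $1,\zeta,\bar\zeta,\zeta^2,\bar\zeta^2$ times a smooth function of $\zeta\bar\zeta$ and the remaining variables. Our substitution sends $\zeta$ to $X-T$ and $\bar\zeta$ to $X+T$. Hence $g_s$ extends smoothly to $\{|T|\le|X|\}$. The Killing field $K=\kappa(X\partial_T+T\partial_X)$ is a boost fixing $\{X=T=0\}$. It therefore generates the bifurcate Killing horizon $\{|T|=|X|\}$, with surface gravity $\kappa$.

On $\Sigma$, the metric $g_s$ and its first derivatives coincide, up to factors of $i$, with those of $G'$ on $\{\operatorname{Im}\zeta=0\}$. Thus \eqref{sob} and \eqref{exp} give (4), after replacing $n$ by $n+2$ in the construction.

Finally, let $dr_*=(r^2+a^2)\Delta^{-1}dr$, so that $r_*$ ranges over $\R$ and $N|dr_*|_q\sim1$. The light cones of $g_s$ are uniformly close to those of $\mathring g$ in an orthonormal frame. So $t$ is a time function, and $|dr_*/dt|\le C$ along causal curves. Since the level sets of $r$ in each time slice are compact, the level sets of $t$ are Cauchy hypersurfaces. Through each point there are also timelike curves with $dr_*/dt=\pm c$, which reach the asymptotic region. This completes the proof of (3).

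\subsection{The solutions are not black strings}

By \eqref{exp}, $g_s=\mathring g+s\dot h+O(s^2)$ locally in $C^6$, where $\dot h$ corresponds to $\dot H$. By Proposition \ref{prop:high}, $\dot h$ has no $z$-components and $\partial_z^2\dot h=-k^2\dot h$, with $k=k(0)$. For indices $\alpha,\beta$ tangent to the Kerr factor, the linearised curvature is therefore
\begin{equation}\label{dR}
\delta\mathrm{Riem}_{\alpha z\beta z}=-\tfrac12\partial_z^2\dot h_{\alpha\beta}=\tfrac12k^2\dot h_{\alpha\beta}.
\end{equation}

Where it is non-zero, $\mathbf u$ is a multiple of a symmetric matrix on the $(f_1,f_3)$-plane with eigenvalues $\pm1$. Since $\|\dot H-\mathbf u\|_{L^2}=o(1)$, there is a point $p_1$ at which $\mathbf u\neq0$ and $|\dot H-\mathbf u|\le o(1)|\mathbf u|$. For large $m$, the second elementary symmetric function $\mathsf e_2(\dot h)$ of the eigenvalues of $\dot h^\alpha{}_\beta$ is thus non-zero at $p_1$.

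The curvature operator $\mathcal R_{\rm Kerr}$ of Kerr is invertible. Indeed, its eigenvalues are non-zero multiples of $M(r\pm ia\cos\theta)^{-3}$. The curvature operator of $\mathring g$ is $\mathcal R_{\rm Kerr}\oplus0$, where the second block acts on the forms $dx^\alpha\wedge dz$. By \eqref{dR} and first order perturbation theory,
\[
\mathcal I(g_s)=\tfrac14k^4s^2\,\mathsf e_2(\dot h)\det\mathcal R_{\rm Kerr}+O(s^3)\qquad\text{at }p_1 .
\]
This is non-zero for small $s\ne0$.

It remains to count Killing fields. Let $B$ be a small ball around $p_1$. Since $a\ne0$, the Killing fields of $\mathring g$ on $B$ are spanned by $\partial_t,\partial_\phi,\partial_z$. The second derivatives of a vector field $Z$ are determined by $Z$ and $\nabla\Lie_Z\mathring g$. So there is a projection $\pi$ onto this span with
\[
\|Z-\pi Z\|_{C^4(B)}\le C\|\Lie_Z\mathring g\|_{C^3(B)} .
\]
If $Z$ is Killing for $g_s$, the right side is at most $C|s|\|Z\|_{C^4(B)}$. Thus $\pi$ is injective on the Killing fields of $g_s$ for small $s$.

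Suppose that $g_s$ has three independent Killing fields along a sequence of non-zero $s\to0$. Then one of them has the form $\partial_z+sW_s$, with $W_s$ bounded in $C^4(B)$. Passing to a subsequential limit, we obtain $\partial_z\dot h=-\Lie_W\mathring g$ on $B$.

The linearised curvature of $\Lie_W\mathring g$ is $\Lie_W\mathrm{Riem}$. Its $\alpha z\beta z$-components vanish, because each of their terms contains a component of $\mathrm{Riem}$ with a $z$-index. Applying \eqref{dR} to $\partial_z\dot h$ gives $\partial_z\dot h=0$ on $B$. Then $\dot h=-k^{-2}\partial_z^2\dot h=0$ on $B$, which contradicts the choice of $p_1$. This proves (5). \qed

\section{Proof of Corollary \ref{cor}}\label{sec:cor}

After a reflection, we may assume that $a\ge0$. Choose $a'$ close to $a$ with $a'/M\in(0,1)\setminus\mathcal Z$, and let $\ell$ be the corresponding constant in Theorem \ref{thm}. For a large integer $\nu$, put $m=\lfloor2\pi\nu\ell/L\rfloor$. Then $k(s)=2\pi\nu/L+O(1)$.

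Lift $g_s$ to the $\nu$-fold cover of the circle. Its asymptotic circle length is
\[
L'=\frac{2\pi\nu}{k(s)}=L\big(1+O(\nu^{-1})\big).
\]
Multiply the lifted metric by $(L/L')^2$, and call the result $g$. This is a vacuum metric with asymptotic circle length exactly $L$. In the correspondingly rescaled coordinates, its data tend, as $s\to0$, to those of a Kerr string with parameters $(M,a')(1+O(\nu^{-1}))$. We choose first $a'$, then $\nu$, and finally $s\ne0$, so that the data of $g$ are $\varepsilon$-close to those of the given string.

By part (3) of Theorem \ref{thm} and uniqueness for the Einstein equations, the exterior of $g$ is the exterior region of the maximal development of these data. It is periodic in time by part (2). It has exactly two independent Killing fields, since the proof of part (5) is local and so applies on the cover.

Choose $r_1$ such that $\mathcal I(g)$ does not vanish identically on $\{r\le r_1\}$. The flow of $K$ is isometric, preserves $r$ and permutes the level sets of $t$. The supremum in \eqref{nodecay} is therefore independent of $t_0$ and positive. Since $\mathcal I$ is a scalar invariant that vanishes on every Kerr string, $g$ cannot converge to one in any gauge. \qed

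\end{document}
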